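\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ul}{{\rm ul}}
\newcommand{\lin}{{\rm lin}}

\begin{document}

\title{Non-uniqueness of spatially quasi-periodic solutions\\ of the Navier--Stokes equation in the plane}
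\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Leray--Hopf solutions of the unforced two-dimensional Navier--Stokes equation are not unique in the class of spatially quasi-periodic vector fields, where energy means energy per unit area. For almost every choice of $M\ge3$ frequencies, uniqueness fails for data of Sobolev regularity $s<\frac{M-2}{2}$ on the torus $\T^M$, and this exponent is sharp. The solutions are smooth in space and time, including at $t=0$, and satisfy the energy equality. As an application, we show that homogeneous statistical solutions in the plane are not determined by their initial distribution.
\end{abstract}

\section{Introduction}\label{sec:intro}
Consider the Navier--Stokes equation in $\R^2$,
\begin{equation}\label{eq:ns}
u_t+u\cdot\nabla u=\Delta u-\nabla{\rm P},\qquad\Div u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
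For periodic or square integrable data, the energy inequality singles out one global solution. This is the classical theory of Leray, Ladyzhenskaya, and Lions--Prodi. Quasi-periodic flows, and the statistically homogeneous flows of turbulence theory, have infinite energy but a finite energy per unit area, which obeys the same balance law. In this paper we show that this averaged energy does {\em not} give uniqueness, even among smooth solutions.

We use the framework of Sun and Topalov \cite{ST}. Fix $M\ge3$ and a linear map $\Om:\R^2\to\R^M$ of rank two. A map $U:\T^M\to\R^2$, where $\T^M=\R^M/\Z^M$, determines the vector fields
\[
u_\theta(x):=U(\theta+\Om x),\qquad\theta\in\T^M .
\]
We call $\theta+\Om(\R^2)$ a {\em leaf} and write $\nabla_\Om$ for the gradient along the leaves. For $l,s\ge0$ the space $H^{l,s}_\Om$ is defined by the norm
\[
\|U\|_{l,s}^2:=\sum_{m\in\Z^M}|\widehat U_m|^2\langle\Lambda_m\rangle^{2l}\langle m\rangle^{2s},\qquad\Lambda_m:=2\pi\Om^Tm,
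\]
where $\langle\cdot\rangle=\sqrt{1+|\cdot|^2}$. It is proved in \cite{ST} that the Euler equation is locally well posed in these spaces for $l\ge2$, $s>\frac M2+1$, and that it conserves the averaged energy $\frac12\|U\|^2_{L^2(\T^M)}$. The natural class of viscous solutions attached to this energy is the following.

\begin{Def}\label{def:LH}
A {\em Leray--Hopf solution} with initial data $U_0$ is a weakly continuous curve $U:[0,\infty)\to L^2(\T^M,\R^2)$ such that $U(0)=U_0$, $\nabla_\Om\cdot U=0$,
\begin{equation}\label{eq:energy}
\|U(t)\|_{L^2}^2+2\int_0^t\|\nabla_\Om U\|_{L^2}^2\,dt'\le\|U_0\|_{L^2}^2,\qquad t\ge0,
\end{equation}
and the equation $U_t+\nabla_\Om\cdot(U\otimes U)=\Delta_\Om U$ holds when tested against trigonometric polynomials $V$ with $\nabla_\Om\cdot V=0$.
\end{Def}

Constant test fields are allowed. This excludes the trivial non-uniqueness produced by a pressure that is linear in $x$. We impose the {\em Diophantine condition}:
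\begin{itemize}
\item[{\bf (DC)}] {\em There are $c>0$ and $N_0\ge0$ such that for all $m\in\Z^M\setminus\{0\}$,}
\[
\dist\big(m,\Om(\R^2)\big)\ge c\,|m|^{-\frac2{M-2}}\big(\log(2+|m|)\big)^{-N_0}.
\]
\end{itemize}
By the Borel--Cantelli lemma, almost every $\Om$ satisfies (DC). So do the eight-, ten- and twelve-fold quasipatterns ($M=4$, $N_0=0$), since a non-zero algebraic integer has norm at least one in absolute value.

\begin{Th}\label{th:main}
Assume that $M\ge3$ and that $\Om$ satisfies {\rm(DC)}.
\begin{itemize}
\item[(i)] There exists a divergence free $U_0$, which belongs to $H^{l,s}_\Om$ for all $l\ge0$ and all $s<\frac{M-2}2$, with a family of pairwise distinct Leray--Hopf solutions $U^\sigma$, $\sigma\in[0,1]$. These solutions satisfy \eqref{eq:energy} with equality, and
\[
\nabla_\Om^jU^\sigma\in C\big([0,\infty),L^p(\T^M)\big)\qquad\text{for all }j\ge0,\ p<\infty .
\]
For every $\theta$ the field $u^\sigma_\theta(t,x)=U^\sigma(t,\theta+\Om x)$ is a $C^\infty$ solution of \eqref{eq:ns} on $[0,\infty)\times\R^2$. The datum $U_0$ can be taken arbitrarily small in any one of the above norms $\|\cdot\|_{l,s}$.
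\item[(ii)] If $s>\frac{M-2}2$, then every divergence free $U_0\in H^{3,s}_\Om$ has exactly one Leray--Hopf solution.
\end{itemize}
\end{Th}

Item (ii) follows quickly from the known theory of bounded solutions. It is included to show that (i) is sharp.

\begin{Rem}
On each compact interval of $(0,\infty)$ the fields $u_\theta^\sigma$ are bounded mild solutions, so their pressure is the usual one. They all agree with the heat flow of the datum to infinite order at $t=0$, uniformly in $x$. The datum itself is unbounded, as it must be.
\end{Rem}

\noindent{\em Statistical solutions:} Following Vishik and Fursikov \cite{VF}, a {\em homogeneous statistical solution} is a probability measure on space-time vector fields that is invariant under translations in $x$, is carried by solutions of \eqref{eq:ns}, and satisfies the energy inequality in the mean. Such measures exist for every homogeneous initial distribution with finite mean energy (\cite{VF}, see also \cite{DFK,Basson}). They are the standard model of freely decaying homogeneous turbulence. To our knowledge it was not known whether they are unique in two dimensions, as individual finite energy solutions are.

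\begin{Th}\label{th:stat}
There is a homogeneous ergodic probability measure on smooth divergence free fields on $\R^2$, under which all derivatives of $u_0$ at a point have finite moments of all orders, that is the initial distribution of a continuum of mutually singular homogeneous statistical solutions. Each of them is ergodic, is carried by $C^\infty$ solutions on $[0,\infty)\times\R^2$, has locally bounded in time moments of all orders for all spatial derivatives, and satisfies the mean energy equality. The statement also holds with ``ergodic'' replaced by ``isotropic''.
\end{Th}

\noindent{\em The mechanism:} The datum consists of disjoint radial vortices, arranged in levels $k=k_0,k_0+1,\dots$. Vortices of higher level are rarer, smaller, and faster. Each vortex is unstable, and viscosity slows it down in such a way that level $k$ is the fastest one near the time $\tau_k=k^{-20}$. When the rates of levels $k+1$ and $k$ cross, the unstable mode passes from one to the other through its far field. Hence a perturbation can come down from level $k=\infty$ in finite time.

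For the difference of two solutions to have positive averaged energy, this perturbation must reach a positive density of vortices. The vortices must therefore form a branching forest, and the amplitudes arriving along different branches must remain comparable after infinitely many steps. We achieve this by inserting relay vortices whose positions cancel, in modulus and in phase, the geometric factor of each step.

\medskip

\noindent{\em Related work\&Discussion:} Bounded data give unique global mild solutions of \eqref{eq:ns} by \cite{GMS}; see \cite{Zelik,Gallay2} for the uniformly local energy theory. Non-unique solutions on $\T^2$ are constructed in \cite{CL,CDP,MNY}, the last two building on \cite{CP}. These solutions are singular at the branching time and necessarily lie outside the Leray--Hopf class. Unstable vortices were used to prove non-uniqueness for forced equations by Vishik \cite{Vishik} and by Albritton, Bru\'e and Colombo \cite{ABC}.

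The closest earlier mechanisms are those of Choi \cite{Choi} and of Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}, for the planar Euler and the three-dimensional Navier--Stokes equations. There an instability is passed along a sequence of ever slower structures with summable delays, in \cite{Choi} by means of the quadrupole far field, as it is here. Their structures accumulate at a singular point of the datum. Our datum is smooth on every leaf, and we need a translation invariant forest in place of a single sequence. The picture of errors travelling through infinitely many scales in finite time goes back to Lorenz \cite{Lorenz}.

We borrow the similarity variables from \cite{GW} and the splitting of the vorticity among vortices from \cite{Gallay1}. The quadratic form in Section \ref{sec:vortex} is Arnold's (cf.\ \cite{GS}), and counting its negative directions to detect instability follows \cite{LZ} (cf.\ also \cite{CCDV}). The instability of the vortex that we use was found numerically in \cite{GM}; we give a proof.

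We do not treat the endpoint $s=\frac{M-2}2$, and we do not claim that the solutions keep any Sobolev regularity across the leaves. Viscosity is used in an essential way, so the proof does not apply to the Euler equation.

\medskip

\noindent{\em Organization of the paper:} Section \ref{sec:vortex} treats a single vortex. In Section \ref{sec:forests} we prove non-uniqueness for forests of vortices. In Section \ref{sec:proof} we construct a quasi-periodic forest and prove Theorems \ref{th:main} and \ref{th:stat}. Two technical lemmas are proved in the Appendix. Throughout, $\R^2=\C$, the positive constants $C,c$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

\section{The Taylor vortex}\label{sec:vortex}
In this section we study the linearization of \eqref{eq:ns} at an explicit decaying vortex. Set
\[
\tau_k:=k^{-20},\quad\kappa_k:=\tfrac{16}9\tau_k^{1/2},\quad\ell_k(t):=(t+\tau_k/3)^{1/2},\quad\Phi_k(t):=\kappa_k\ell_k(t)^{-4},
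\]
and write $\xi=x/\ell_k=re^{i\alpha}$, $\rho=r^2/4$. The radial stream function $\psi_k:=-2\kappa_k\ell_k^{-2}e^{-\rho}$ solves the heat equation, so $\nabla^\perp\psi_k$ solves \eqref{eq:ns}. Its angular velocity is $\Phi_k\zeta$ and its vorticity is $\Phi_kW$, where
\[
\zeta:=e^{-\rho},\qquad W:=2(1-\rho)e^{-\rho}.
\]
Let $\chi\in[0,1]$. For a vorticity perturbation $\ell_k^{-4}g(t,\xi)$ of the vortex $\chi\nabla^\perp\psi_k$, the linearized equation with a source $F$ reads
\begin{equation}\label{eq:single}
\p_tg=\ell_k^{-2}\LL g+\chi\Phi_kLg+F,
\end{equation}
where $\LL:=\Delta+\frac12\xi\cdot\nabla+2$ and $Lg:=-\zeta\p_\alpha g-\nabla^\perp\Delta^{-1}g\cdot\nabla W$. We have
\begin{equation}\label{eq:K}
W'(r)/r=-K\,(\zeta-c_*),\qquad c_*:=e^{-2},\qquad K:=\frac{\rho-2}{e^{\rho-2}-1}>0 .
\end{equation}
Denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and scalar product in $L^2(K^{-1}d\xi)$. Let $X$ be the subspace of real $g$ with $\int g=0$ and $\int\xi g=0$. Both $\LL$ and $L$ preserve these conditions. The weight $A=K^{-1}=\int_0^1e^{\mu(\rho-2)}d\mu$ satisfies $cA\le A_\rho\le A$ and $A_{\rho\rho}\le A_\rho$. Integrating by parts, we get
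\begin{equation}\label{eq:diss}
\|\xi g\|\le C(\|g\|+\|\nabla g\|),\qquad\langle\LL g,g\rangle\le-\|\nabla g\|^2+2\|g\|^2 .
\end{equation}

\begin{Prop}\label{prop:spectral}
There exist $\lambda\in\C$ with $\gamma:=\re\lambda>0$, a smooth function $\phi=\phi_2(r)e^{2i\alpha}$ with $L\phi=\lambda\phi$, a functional $a(g)=\int g\,\phi_2^*(r)e^{-2i\alpha}d\xi$, and a quadratic form $\EE$ on $X$ with the following properties. Here $g^\perp:=g-\re(a(g)\phi)$.
\begin{itemize}
\item[(i)] We have $a(\re(\beta\phi))=\beta$ for $\beta\in\C$, and $a(Lg)=\lambda a(g)$. The functions $e^{\rho}\phi$ and $\phi_2^*e^{-2i\alpha}$ are smooth, and all their derivatives grow at most polynomially.
\item[(ii)] We have $\EE(g)=\EE(g^\perp)\asymp\|g^\perp\|^2$ and $\EE(Lg,g)\le\frac\gamma2\EE(g)$. Moreover, $\EE(h,g)=\langle h,g\rangle+\int h\,Tg\,d\xi$ for a bounded operator $T:X\to H^1(\langle\xi\rangle^{-10}d\xi)$.
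\item[(iii)] We have $\int\phi\,\bar\xi^2d\xi\ne0$ and $a\big(\re(rW'e^{2i\alpha})\big)\ne0$.
\end{itemize}
\end{Prop}

We start with a preparation. For $m\ge1$ put $\Delta_m:=\p_r^2+r^{-1}\p_r-m^2r^{-2}$. On complex profiles $f\in L^2(K^{-1}r\,dr)$ define
\[
J_m:=I-K(-\Delta_m)^{-1},\qquad Q_m(f,h):=\langle J_mf,h\rangle,\qquad H_m:=c_*+(\zeta-c_*)J_m .
\]
The operator $I-J_m$ is compact, self-adjoint and non-negative. The operator $H_m$ is bounded and symmetric with respect to $Q_m$. By \eqref{eq:K}, $L$ acts on the profile of $\re(fe^{im\alpha})$ as $-imH_m$. It vanishes on radial functions.

\begin{Lem}\label{lem:index}
{\rm(i)} $J_m\ge\frac19$ for $m\ge3$. {\rm(ii)} $J_1$ and $J_2$ are invertible, $Q_1$ has at most one negative direction, and $Q_2$ has exactly one. {\rm(iii)} $H_2$ has no real eigenvalue.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:index}]
Substituting $\psi=(-\Delta_m)^{-1}f$, we see that the negative directions and the kernel of $Q_m$ correspond to those of
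\[
q_m(\psi):=\int_0^\infty\big(|\psi'|^2+m^2r^{-2}|\psi|^2-K|\psi|^2\big)r\,dr .
\]
Comparing $e^x$ with $1+x+x^2/2$ gives $K\le2/\rho=8/r^2$. Hence $\|I-J_m\|\le8/m^2$, which proves (i).

For real $c$ put $\psi_c:=r(\zeta-c)$, so that $\Delta_1\psi_c=W'$. By \eqref{eq:K}, $(\Delta_1+K)\psi_{c_*}=0$. The function $\psi_{c_*}$ has one positive zero $r_*$. If $\psi(r_*)=0$, then
\[
q_1(\psi)=\int\psi_{c_*}^2\,\big|(\psi/\psi_{c_*})'\big|^2r\,dr\ge0,
\]
and $q_2(\psi)>0$ unless $\psi=0$. So $q_1$ has at most one negative direction, and $q_2$ has at most one non-positive direction. An element of the kernel of $q_1$ would be a multiple of the unbounded function $\psi_{c_*}$, so this kernel is trivial.

It remains to find a negative direction of $q_2$. For $\psi=\rho e^{-\rho/2}$,
\[
\tfrac12q_2(\psi)=\tfrac32-\int_0^\infty\rho^2e^{-\rho}K\,d\rho .
\]
Since $\sinh y\le ye^{y^2/6}$ for $y\ge0$, we have $K\ge e^{1-\rho/2}e^{-(\rho-2)^2/24}$. The measure $\rho^2e^{-3\rho/2}d\rho$ has mass $\frac{16}{27}$, mean $2$ and variance $\frac43$. By Jensen's inequality the last integral is at least
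\[
\tfrac{16}{27}\,e\cdot e^{-1/18}>\tfrac{16}{27}\cdot\tfrac{27}{10}\cdot\tfrac{17}{18}=\tfrac{68}{45}>\tfrac32 .
\]
This proves (ii).

Let $H_2f=cf$ with $c$ real. If $c=c_*$, then $J_2f=0$, so $f=0$. Let $c\ne c_*$ and $\psi=(-\Delta_2)^{-1}f$. The eigenvalue equation is
\begin{equation}\label{eq:rayleigh}
(\zeta-c)f=-(W'/r)\,\psi .
\end{equation}
If $\zeta(r_c)=c$ for some $r_c>0$, then $W'(r_c)\ne0$, and $f\in L^2_{\rm loc}$ forces $\psi(r_c)=0$. On each maximal interval where $\psi_c\ne0$, the quotient $h=\psi/\psi_c$ satisfies $(r\psi_c^2h')'=3\psi_c^2h/r$. Multiply by $\bar h$ and integrate. The boundary term is $r\psi'\bar\psi-r|\psi|^2\psi_c'/\psi_c$. It tends to zero at $0$ and at $r_c$. It also tends to zero at infinity, where $\psi=O(r^{-2})$, $\psi'=O(r^{-3})$ and $r\psi_c'/\psi_c=O(r^2)$. Hence $h=0$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spectral}]
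By Pontryagin's theorem \cite[Ch.~IX]{Bognar}, a bounded self-adjoint operator on a Pontryagin space with exactly one negative square has an eigenvector. Thus $H_2\phi_2=c\phi_2$ for some $\phi_2\ne0$, and $c\notin\R$ by Lemma \ref{lem:index}. Since $H_2\bar\phi_2=\bar c\bar\phi_2$, we may assume that $\operatorname{Im}c>0$. Put $\lambda:=-2ic$.

Both $\phi_2$ and $\bar\phi_2$ are isotropic for $Q_2$. As there is no isotropic plane, $Q_2(\phi_2,\bar\phi_2)\ne0$. The $Q_2$-orthogonal complement of these two vectors is $H_2$-invariant, and $Q_2$ is coercive on it. Write the profile of the second harmonic of $g$ as $a\phi_2+\tilde a\bar\phi_2+f_2$, with $f_2$ in this complement. This defines $a=a(g)$. With $\psi=(-\Delta_2)^{-1}\phi_2$, equation \eqref{eq:rayleigh} gives
\[
K^{-1}J_2\phi_2=(c-c_*)\,\psi/(\zeta-c),
\]
and $\phi_2^*$ is a non-zero multiple of this function. Item (i) now follows from \eqref{eq:rayleigh} and elliptic regularity.

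By \eqref{eq:rayleigh}, both numbers in (iii) are non-zero multiples of $\int\phi_2r^3dr$. If this integral were zero, then
\[
\psi(r)=\frac14\int_r^\infty\Big(\frac{r^2}{\varrho^2}-\frac{\varrho^2}{r^2}\Big)\phi_2(\varrho)\,\varrho\,d\varrho .
\]
Since $|\phi_2|\le C\langle r\rangle^2e^{-\rho}|\psi|$, this would give $\psi=0$ for large $r$. By uniqueness for \eqref{eq:rayleigh}, $\psi$ would vanish identically. This proves (iii).

Consider the first harmonic. We have $J_1W'=c_*Kr$, $H_1W'=0$ and $Q_1(W',W')=0$. The profiles $f_1$ allowed in $X$ form the $Q_1$-orthogonal complement of $W'$. By Lemma \ref{lem:index} (ii), $Q_1\ge0$ on this complement, with null space $\C W'$. Therefore, for $\epsilon>0$ the form
\[
\EE_1(f_1):=Q_1(f_1,f_1)+\epsilon^2|\langle f_1,W'\rangle|^2
\]
is coercive there, and $|\langle H_1f_1,W'\rangle|\le CQ_1(f_1,f_1)^{1/2}$. Hence $\re\EE_1(-iH_1f_1,f_1)\le C\epsilon\,\EE_1(f_1)$. Fix $\epsilon$ with $C\epsilon\le\gamma/2$.

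Let $g_0$ be the radial part of $g$, and let $f_m$, $m\ge3$, be the remaining profiles. Set
\[
\EE(g):=\|g_0\|^2+\pi\Big(\EE_1(f_1)+|\tilde a|^2+\sum_{m\ge2}Q_m(f_m,f_m)\Big).
\]
The flow of $L$ conserves the forms $Q_m$ and decreases $|\tilde a|$. This gives the inequalities in (ii). The operator $T$ is the sum of $g\mapsto\Delta^{-1}(g-g_0)$ and an operator of finite rank, whose range consists of smooth functions with polynomially bounded derivatives.
\end{proof}

For a source $F$ with vanishing mass and first moments put
\[
[F]:=\inf\big\{\|F_0\|+\ell_kt^{-1/2}\|F_1\|\ \big|\ F=F_0+\Div F_1\big\},
\]
and let $|g|_*^2:=|a(g)|^2+\EE(g)\asymp\|g\|^2$. By \eqref{eq:diss} and Lions' theorem, \eqref{eq:single} is well posed in $X$ on compact intervals of $(0,\infty)$ when $[F]\in L^2_t$.

\begin{Lem}\label{lem:ineq}
There is $\lambda_1\in\C$ such that the solutions of \eqref{eq:single} satisfy, uniformly in $k$ and $\chi$,
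\begin{align}
&\tfrac d{dt}|g|_*^2\le\big(2\gamma\Phi_k+C/t\big)|g|_*^2+Ct[F]^2,\label{eq:I1}\\
&\big|\tfrac d{dt}a(g)-(\lambda\chi\Phi_k+\lambda_1\ell_k^{-2})a(g)-a(F)\big|\le Ct^{-1}\EE(g)^{1/2},\label{eq:I2}\\
&\tfrac d{dt}\EE(g)\le\big(\tfrac32\gamma\Phi_k+C/t\big)\EE(g)+C\Phi_k^{-1}\big(t^{-2}|a(g)|^2+\|F'\|^2\big)+Ct[F'']^2\label{eq:I3}
\end{align}
for any splitting $F=F'+F''$ with $F'\in X$. Moreover, $|a(F)|\le C[F]$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:ineq}]
Put $\lambda_1:=a(\re\LL\phi)$. By rotation invariance, $a(\LL g)=\lambda_1a(g)+O(\|g^\perp\|)$. Since $\ell_k^2\ge t$, this gives \eqref{eq:I2}. By \eqref{eq:diss} and Proposition \ref{prop:spectral} (ii),
\begin{align*}
\EE(\LL g,g)&\le-\tfrac12\|\nabla g^\perp\|^2+C\EE(g)+C|a(g)|\EE(g)^{1/2},\\
|\EE(F_0+\Div F_1,g)|&\le C\|F_0\|\EE(g)^{1/2}+C\|F_1\|\big(\|\nabla g^\perp\|+\EE(g)^{1/2}\big).
\end{align*}
Combine these with $\EE(Lg,g)\le\frac\gamma2\EE(g)$. Young's inequality gives \eqref{eq:I3} and, together with \eqref{eq:I2}, also \eqref{eq:I1}.
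\end{proof}

\section{Forests of vortices}\label{sec:forests}
In this section we prove non-uniqueness for a general class of vortex configurations. Put $\iota_k(x):=x$ for even $k$ and $\iota_k(x):=\bar x$ for odd $k$.

\begin{Def}\label{def:forest}
Let $1\le h_k\le e^{k^2}$ and $0<\epsilon_k\le1$, $k\ge k_0$, with $\sum\epsilon_k<\infty$. A {\em forest} consists of disjoint sets $Z_k\subset\C$, $k\ge k_0$, called {\em levels}. Each $y\in Z_k$ carries a {\em parent} $y^+\in Z_{k+1}$, an {\em intensity} $\chi_y\in[0,1]$, and a number $b_y\in\C$ with $1\le|b_y|\le100$. We require:
\begin{itemize}
\item[{\rm(F1)}] distinct points of $Z:=\bigcup_kZ_k$ are at distance at least $10$;
\item[{\rm(F2)}] $b_y=\big(h_k/\iota_k(y-y^+)\big)^4\,b_{y^+}$ for $y\in Z_k$;
\item[{\rm(F3)}] $\sum_{z\in Z_{k+1}\setminus\{y^+\}}|y-z|^{-4}\le\epsilon_kh_k^{-4}$ for $y\in Z_k$.
\end{itemize}
A point is {\em pure} if it and all its ancestors have intensity one.
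\end{Def}

The intensities will allow us to cut off the vortices smoothly across the leaves. Fix a radial $\eta\in C_c^\infty(B(0,1))$ that equals one on $B(0,\frac12)$. Set
\[
\bar u_k(t):=e^{t\Delta}\nabla^\perp\big(\eta\,\psi_k(0)\big),\qquad\bar u_y(t,x):=(-1)^k\chi_y\,\bar u_k(t,x-y)\quad(y\in Z_k),
\]
and $\bar u:=\sum_{y\in Z}\bar u_y$. Each $\bar u_y$ is a radial solution of \eqref{eq:ns}, and these solutions have disjoint supports at $t=0$. We write $H^1_\ul$ for the space with norm $\sup_x\|\cdot\|_{H^1(B(x,1))}$, and similarly for other uniformly local spaces. Let $\PP$ be the Leray projection.

\begin{Th}\label{th:forest}
Let $k_0$ be large enough. Then for every forest, equation \eqref{eq:ns} with $u_0=\bar u(0)$ has solutions $u^\sigma\in C^\infty([0,\infty)\times\R^2)$, $\sigma\in[0,1]$, with the following properties.
\begin{itemize}
\item[(i)] On compact intervals of $(0,\infty)$, $u^\sigma$ is a mild solution that is bounded with all its derivatives. For some $T>0$,
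\[
\|\nabla^j(u^\sigma-\bar u)(t)\|_{L^\infty}\le C_je^{-c_j/\sqrt t},\qquad 0<t\le T,\ j\ge0 .
\]
All these bounds depend only on $k_0$, $(h_k)$ and $(\epsilon_k)$.
\item[(ii)] If the forest has a pure point, then there are numbers $A_k$, independent of $\sigma$ and positive for large $k$, such that $\|(u^\sigma-\bar u)(\tau_k)\|_{H^1_\ul}/A_k\to\sigma$ as $k\to\infty$.
\item[(iii)] The construction commutes with translations of the forest and preserves measurable dependence on parameters.
\end{itemize}
\end{Th}

\noindent{\em The linear system:} For $y\in Z_k$ write $\ell_y,\kappa_y,\Phi_y$ for $\ell_k,\kappa_k,\Phi_k$. In the {\em variables of $y$}, a vorticity is written as
\[
(-1)^k\ell_y^{-4}g(\xi),\qquad\xi=\iota_k(x-y)/\ell_y .
\]
The map $\om(x)\mapsto-\om(\bar x)$ is a symmetry of the vorticity equation, so Section \ref{sec:vortex} applies to both parities of $k$. For $g=(g_y)\in\XX:=\ell^\infty(Z,X)$ let $w_y$ be the velocity field with vorticity $g_y$. Let $c_{yz}$ be the average of $w_z$ over $B(y,\ell_y)$.

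Put $v\otimes_se:=v\otimes e+e\otimes v$. For a divergence free field $e$, let $\mathcal B_y(e)$ be
\[
-\curl\Div(\bar u_y\otimes_se)=-\Div\big(\bar u_y\curl e+e\curl\bar u_y\big),
\]
written in the variables of $y$. It has zero mass and zero first moments. Define
\[
C_{yy}g_y:=\mathcal B_y(w_y)-\chi_y\Phi_yLg_y,\qquad C_{yz}g_z:=\mathcal B_y(w_z-c_{yz})\quad(z\ne y).
\]
The constants $c_{yz}$ only translate the vortex at $y$, and we will restore them later. Our linear system is
\begin{equation}\label{eq:system}
\p_tg_y=\ell_y^{-2}\LL g_y+\chi_y\Phi_yLg_y+\sum_{z\in Z}C_{yz}g_z,\qquad y\in Z .
\end{equation}
Put $I_k:=[\tau_{k+1},\tau_k]$ and $\mathfrak q(g):=\int g\,\bar\xi^2d\xi$. The next lemma is proved in the Appendix.

\begin{Lem}\label{lem:coupling}
For $0<t\le\tau_{k_0}$ and $y,z\in Z$ we have:
\begin{itemize}
\item[(i)] $[C_{yz}g_z]\le C\kappa_y\langle y-z\rangle^{-4}\big(1+t^{-1/2}e^{-c/\ell_z^2}\big)\|g_z\|$.
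\item[(ii)] If $y\in Z_k$, $z\in Z_{k+1}$ and $t\in I_k$, then
\[
C_{yz}g_z=\kappa_k\chi_y\re\Big(\frac{3i}{2\pi}\,\frac{\mathfrak q(g_z)}{\iota_k(y-z)^4}\,rW'e^{2i\alpha}\Big)+F,\qquad[F]\le\frac{C\kappa_k\tau_k^{1/2}}{|y-z|^4}\|g_z\| .
\]
\item[(iii)] $\|w_z\|_{H^1(B(x,1))}\le Ct^{-C}\langle x-z\rangle^{-3}\|g_z\|$ and $[\mathcal B_y(e)]\le Ct^{-C}\|e\|_{H^1_\ul}$.
\end{itemize}
\end{Lem}

By (i), (F1) and \eqref{eq:I1}, the system \eqref{eq:system} is uniquely solvable in $\XX$, by iteration, on compact intervals of $(0,\tau_{k_0}]$.

\medskip

\noindent{\em The growth rates:} We have
\[
\Phi_j(t)=t^{-3/2}f\big(\log(t/\tau_j)\big),\qquad f(v):=\tfrac{16}9e^{3v/2}\big(e^v+\tfrac13\big)^{-2}.
\]
The function $\log f$ is strictly concave, and $f(v)=1-\frac3{16}v^2+O(v^3)$. Hence $\Phi_j\le t^{-3/2}$, with equality at $t=\tau_j$. Since $\log(\tau_k/\tau_{k+1})\sim20/k$, the following holds for large $k$, with $\tau=\tau_k$.
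\begin{itemize}
\item[(R1)] We have $|I_k|\asymp\tau/k$. On $I_k$ the largest rate is $\Phi_{k+1}$ up to a time $t_*$ in the middle third of $I_k$, and it is $\Phi_k$ after $t_*$.
\item[(R2)] On the first and last quarters of $I_k$, the largest rate exceeds all others by at least $ck^{-2}\tau^{-3/2}$.
\item[(R3)] On $I_k$ we have $\frac d{dt}(\Phi_k-\Phi_{k+1})=\big(\frac{15}2+o(1)\big)k^{-1}\tau^{-5/2}$.
\end{itemize}
Let $\Psi$ be a primitive of $\gamma\max_j\Phi_j$. Then
\begin{equation}\label{eq:Psi}
\Psi(t)=-(2\gamma+o(1))\,t^{-1/2},\qquad t\to0 .
\end{equation}
The main step is to show that during $I_k$ the unstable mode passes from parents to children with a summable relative error.

\begin{Prop}\label{prop:transfer}
For $t\in I_k$, the evolution operator of \eqref{eq:system} from $\tau_{k+1}$ to $t$ has norm at most $Ce^{\Psi(t)-\Psi(\tau_{k+1})}$ in $\XX$. For $t=\tau_k$ it equals $\vartheta_k(P_k+R_k)$, where
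\[
\log\vartheta_k=\Psi(\tau_k)-\Psi(\tau_{k+1})+O(k^2),\qquad\|R_k\|\le C(\epsilon_k+k^{-2}),
\]
$(P_kg)_y=0$ for $y\notin Z_k$, and
\[
(P_kg)_y=\re\Big(e^{i\alpha_k}\mu_y\,\frac{b_y}{b_{y^+}}\,a(g_{y^+})\,\phi\Big),\qquad y\in Z_k .
\]
Here $\alpha_k\in\R$, $|\mu_y|\le1$, and $\mu_y=1$ if $\chi_y=\chi_{y^+}=1$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Write $\tau=\tau_k$, $\kappa=\kappa_k$, $H=h_k^{-4}$ and $\varepsilon=\kappa\tau^{7/4}H$. Let $\|g(\tau_{k+1})\|_\XX\le1$. Put $\tilde g:=e^{\Psi(\tau_{k+1})-\Psi(t)}g$ and $\tilde F_y:=\sum_zC_{yz}\tilde g_z$.

\smallskip

{\em Step 1: An a priori bound.} Define non-decreasing functions $G_\pm$ on $I_k$ by $G_\pm(\tau_{k+1})=0$ and
\[
G_-'=\Psi'-\gamma\max_{j\ne k+1}\Phi_j,\qquad G_+'=\Psi'-\gamma\max_{j\ne k}\Phi_j,
\]
and set $e_\pm:=e^{-G_\pm}$. By (R1), $e_+=1$ before $t_*$ and $e_-$ is constant after $t_*$. By (R2),
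\begin{equation}\label{eq:gain}
e_-(t_*)+e_+(\tau_k)\le e^{-ck^7}\le\varepsilon .
\end{equation}
Take $G=G_+$ if $y\in Z_{k+1}$, $G=G_-$ if $y\in Z_k$, and $G=G_++G_-$ otherwise. In each case $G'\le\Psi'-\gamma\Phi_y$, so \eqref{eq:I1} gives
\begin{equation}\label{eq:duhamel}
e^{G(t)}\|\tilde g_y(t)\|\le C+C\tau\sup_{t'\le t}e^{G(t')}[\tilde F_y(t')] .
\end{equation}

Let $\varpi(y):=\sum_{z\in Z_{k+1}}\langle y-z\rangle^{-4}$. By (F1)--(F3),
\[
\varpi\le C,\qquad\varpi\le CH\ \text{ on }Z_k,\qquad\sum_{z\in Z}\langle y-z\rangle^{-4}\varpi(z)\le C\varpi(y).
\]
Define the weights
\[
m_y(t):=\begin{cases}
e_++\varepsilon,&y\in Z_{k+1},\\
e_-+\kappa\tau^{7/8}H,&y\in Z_k,\\
e_-+\tau^{7/8}e_+\varpi(y)+\varepsilon,&\text{otherwise},
\end{cases}
\]
and let $B:=\sup_{y,t}\|\tilde g_y(t)\|/m_y(t)$, which is finite. The factor $1+t^{-1/2}e^{-c/\ell_z^2}$ in Lemma \ref{lem:coupling} (i) is at most $C$ for $z\in Z_k\cup Z_{k+1}$, and at most $C\tau^{-1/2}$ for all $z$. Hence the points $z\in Z_{k+1}$ contribute at most $CB\kappa_y(e_+\varpi(y)+\varepsilon)$ to $[\tilde F_y]$. All the other points contribute at most
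\begin{equation}\label{eq:others}
CB\kappa_y\big(\tau^{3/8}e_+\varpi(y)+\kappa\tau^{7/8}H+\tau^{-1/2}e_-\big).
\end{equation}
Insert these bounds in \eqref{eq:duhamel}, and use \eqref{eq:gain} and the monotonicity of $e_\pm$. The source then contributes to $\|\tilde g_y(t)\|$ at most $CB$ times
\[
\begin{cases}
\tau\kappa\big(\tau^{-1/2}(e_++\varepsilon)+\kappa\tau^{7/8}H\big),&y\in Z_{k+1},\\
\tau\kappa\big(H+\tau^{-1/2}e_-\big),&y\in Z_k,\\
\tau\big(e_+\varpi(y)+\kappa\tau^{7/8}H+\tau^{-1/2}e_-\big),&\text{otherwise}.
\end{cases}
\]
Each of these expressions is at most $C\tau^{1/8}m_y$. Thus $B\le C+C\tau^{1/8}B$, and so $B\le C$ when $k_0$ is large. This proves the first assertion. It also shows that
\begin{equation}\label{eq:off}
\|\tilde g_y(\tau_k)\|\le C\varepsilon,\qquad y\notin Z_k .
\end{equation}

\smallskip

{\em Step 2: The parents.} On the levels $k$ and $k+1$ we have $\Phi_y\asymp\tau^{-3/2}$. If $G(\tau_{k+1})=0$ and $0\le G'\le\Psi'-\gamma\Phi_y$, then \eqref{eq:I3} gives, for $\tilde F_y=F'+F''$,
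\begin{multline}\label{eq:refined}
e^{G(t)}\EE(\tilde g_y(t))^{1/2}\le Ce^{-c\tau^{-3/2}(t-\tau_{k+1})}\\
+C\sup_{t'\le t}e^{G(t')}\big(\tau^{1/2}|a(\tilde g_y)|+\tau^{3/2}\|F'\|+\tau^{5/4}[F'']\big).
\end{multline}
For $z\in Z_{k+1}$, Step 1 gives $\|\tilde g_z\|+[\tilde F_z]\le C$. Apply \eqref{eq:refined} with $G=0$ and $F'=0$, and then integrate \eqref{eq:I2}. With $a_z:=a(g_z(\tau_{k+1}))$ we obtain
\begin{equation}\label{eq:parent}
\mathfrak q(\tilde g_z(t))=c_1\,e^{\Psi(\tau_{k+1})-\Psi(t)}E_z(t)\,a_z+O\big(\tau^{1/2}+e^{-c\tau^{-3/2}(t-\tau_{k+1})}\big).
\end{equation}
Here $c_1=\frac12\int\phi\,\bar\xi^2d\xi\ne0$ and $E_z(t):=\exp\int_{\tau_{k+1}}^t(\lambda\chi_z\Phi_z+\lambda_1\ell_z^{-2})\,dt'$.

\smallskip

{\em Step 3: The children.} Let $y\in Z_k$. Let $F'$ be the sum over $z\in Z_{k+1}$ of the principal terms in Lemma \ref{lem:coupling} (ii), evaluated at $\tilde g_z$, and let $F''=\tilde F_y-F'$. By that lemma and \eqref{eq:others},
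\[
\|F'\|\le C\kappa H,\qquad[F'']\le C(\kappa\tau^{3/8}H+e_-).
\]
Hence \eqref{eq:refined} with $G=G_-$ gives
\begin{equation}\label{eq:childE}
\EE(\tilde g_y)^{1/2}\le C(e_-+\kappa\tau^{11/8}H).
\end{equation}
Now integrate \eqref{eq:I2} and use \eqref{eq:parent}. The integrating factor for $a(\tilde g_y)$ from $t$ to $\tau_k$ has modulus at most $Ce_-(\tau_k)/e_-(t)$. So the initial value and all terms containing $e_-$ contribute $O(\varepsilon)$. We obtain
\begin{equation}\label{eq:childa}
a(\tilde g_y(\tau_k))=c_2\kappa\sum_{z\in Z_{k+1}}\frac{\II(\chi_y,\chi_z)}{\iota_k(y-z)^4}\,a_z+O(\kappa\tau^{11/8}H).
\end{equation}
Here $c_2\ne0$ by Proposition \ref{prop:spectral} (iii), and
\[
\II(\chi_y,\chi_z):=\chi_y\,e^{\Psi(\tau_{k+1})-\Psi(\tau_k)}\int_{I_k}\frac{E_y(\tau_k)}{E_y(t)}\,E_z(t)\,dt .
\]

\smallskip

{\em Step 4: The transfer integral.} Put $S(t):=\int_{t_*}^t(\Phi_k-\Phi_{k+1})\,dt'$ and $\mathsf w:=k^{1/2}\tau^{5/4}$. Up to a factor of modulus one that depends only on $k$,
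\[
\II(\chi,\chi')=\chi\int_{I_k}e^{-\lambda S(t)}e^{-\lambda Y(t)}\varrho(t)\,dt .
\]
Here $\varrho=1+O(1/k)$ does not depend on $\chi,\chi'$, and
\[
Y(t):=(1-\chi)\int_t^{\tau_k}\Phi_k\,dt'+(1-\chi')\int_{\tau_{k+1}}^t\Phi_{k+1}\,dt'\ge0 .
\]
By (R3), $S=(\frac{15}4+o(1))(t-t_*)^2/\mathsf w^2$ uniformly on $I_k$. Also $|I_k|/\mathsf w\asymp k^{7/2}$. By dominated convergence,
\[
\mathsf w^{-1}|\II(1,1)|\to\Big|\int_\R e^{-15\lambda x^2/4}dx\Big|\ne0,\qquad k\to\infty .
\]
By (R1), $|Y(t)-Y(t_*)|\le CY(t_*)|t-t_*|/|I_k|$. Since $Y\ge0$ and $\re\lambda>0$, it follows that
\[
\big|e^{-\lambda Y(t)}-e^{-\lambda Y(t_*)}\big|\le C|t-t_*|/|I_k| .
\]
Consequently
\[
\II(\chi,\chi')=\big(\chi e^{-\lambda Y(t_*)}+O(k^{-7/2})\big)\,\II(1,1).
\]
Let $\mu_y$ be the value of $\chi e^{-\lambda Y(t_*)}$ at $(\chi,\chi')=(\chi_y,\chi_{y^+})$. Define $\vartheta_k>0$ and $\alpha_k$ by
\[
\vartheta_ke^{i\alpha_k}=c_2\,\kappa H\,\II(1,1)\,e^{\Psi(\tau_k)-\Psi(\tau_{k+1})}.
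\]
By (F2), the term $z=y^+$ in \eqref{eq:childa} gives $P_k$, up to a relative error $O(k^{-7/2})$. By (F3), the other terms give a relative error $O(\epsilon_k)$. Finally, divide the remainders in \eqref{eq:off}, \eqref{eq:childE} and \eqref{eq:childa} by $\kappa H\mathsf w$. The results are $O(\tau^{1/8})=O(k^{-5/2})$. This completes the proof.
\end{proof}

\begin{Lem}\label{lem:linear}
The system \eqref{eq:system} has a solution $g^\lin$ on $(0,\tau_{k_0}]$ such that, as $t\to0$,
\[
\|g^\lin(t)\|_\XX\le\exp\big(-(2\gamma+o(1))t^{-1/2}\big).
\]
Moreover, there are $\Theta_k=\exp\big(-(2\gamma+o(1))\tau_k^{-1/2}\big)$ and $\beta_k\in\R$ such that $\|g^\lin(\tau_k)\|_\XX\le C\Theta_k$ and, for pure $y\in Z_k$,
\[
\Theta_k^{-1}g_y^\lin(\tau_k)=\re(e^{i\beta_k}b_y\phi)+o(1)\quad\text{in }X,\qquad k\to\infty .
\]
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
Consider the product $\mu_y\mu_{y^+}\mu_{y^{++}}\cdots$. Let $\nu_y$ be its value if all but finitely many factors equal one, and let $\nu_y=0$ otherwise. Then $\nu_y=\mu_y\nu_{y^+}$, and $\nu_y=1$ for pure $y$. Choose $\beta_k$ with $\beta_k=\beta_{k+1}+\alpha_k$. Define $n^k\in\XX$ by $n_y^k=\re(e^{i\beta_k}\nu_yb_y\phi)$ on $Z_k$ and $n_y^k=0$ elsewhere. Then $P_kn^{k+1}=n^k$.

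The quotients $b_y/b_{y^+}$ telescope, so the products $P_k\cdots P_j$ are uniformly bounded. Since $\sum\|R_j\|<\infty$, the products $(P_k+R_k)\cdots(P_j+R_j)$ are uniformly bounded as well. Hence the limit
\[
x^k:=\lim_{j\to\infty}(P_k+R_k)\cdots(P_j+R_j)\,n^{j+1}
\]
exists, and $\|x^k-n^k\|_\XX\le C\sum_{j\ge k}\|R_j\|$. Put $\Theta_k:=\prod_{k_0\le j<k}\vartheta_j^{-1}$ and $g^\lin(\tau_k):=\Theta_kx^k$. By Proposition \ref{prop:transfer}, these values belong to a single solution. The size estimates follow from $\log\Theta_k=\Psi(\tau_k)+O(k^3)$ and \eqref{eq:Psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:forest}]
For a curve $g(t)$ in $\XX$ put
\[
d_y(t):=-\int_0^t\sum_{z\ne y}c_{yz}\,dt',\qquad\VV[g]:=\sum_{y\in Z}\big(w_y+d_y\cdot\nabla\bar u_y\big).
\]
We look for $u^\sigma=\bar u+w$ with $w=\VV[g]+w_*$. We require that $g$ solve \eqref{eq:system} with the additional source $\mathcal B_y(w_*)$, and that
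\begin{equation}\label{eq:wstar}
w_*=-\int_0^te^{(t-t')\Delta}\PP\Div\mathcal T\,dt',\qquad\mathcal T:=w\otimes w+\sum_{y\ne z}\big(\bar u_y\otimes\bar u_z+\bar u_y\otimes_s(d_z\cdot\nabla\bar u_z)\big).
\end{equation}

{\em Construction.} Write $g=\sigma g^\lin+h$, and consider the unit ball of the norm
\[
\sup_{0<t\le T}\Big(e^{3\gamma/\sqrt t}\|h(t)\|_\XX+e^{3.4\gamma/\sqrt t}\|w_*(t)\|_{H^1_\ul}\Big).
\]
Since $\Phi_k\le t^{-3/2}$, inequality \eqref{eq:I1} shows that for small $T$ equation \eqref{eq:single} has a unique solution with
\[
\sup_{t\le T}e^{3\gamma/\sqrt t}\|h\|\le C\sup_{t\le T}t^{5/4}e^{3\gamma/\sqrt t}[F],
\]
whenever $e^{3\gamma/\sqrt t}[F]\le Ct^{-1}$. It is the limit of the solutions with $F$ cut off near $t=0$. We apply this with $F=\sum_zC_{yz}h_z+\mathcal B_y(w_*)$, for which Lemma \ref{lem:coupling} gives
\[
[F]\le Ct^{-1/2}\|h\|_\XX+Ct^{-C}\|w_*\|_{H^1_\ul}.
\]

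The kernel of $e^{t\Delta}\PP\Div$ is bounded by $C(\sqrt t+|x|)^{-3}$. Hence this operator maps $W^{1,3/2}_\ul$ to $H^1_\ul$ with norm at most $Ct^{-2/3}$. By Lemmas \ref{lem:coupling} (iii) and \ref{lem:linear}, $\|w\|_{H^1_\ul}\le e^{-1.8\gamma/\sqrt t}$ on the unit ball if $T$ is small. By (F1) and \eqref{eq:A3}, the sum in $\mathcal T$ is $O(e^{-c/t})$ in $C^1_b$. Therefore $\|\mathcal T\|_{W^{1,3/2}_\ul}\le Ce^{-3.6\gamma/\sqrt t}$. The same estimates apply to differences. So for small $T$ the equations for $(h,w_*)$ define a contraction of the unit ball, and we take its fixed point.

\smallskip

{\em The equation.} For a constant vector $v$ we have $\PP\Div(\bar u_y\otimes_sv)=v\cdot\nabla\bar u_y$. The equation for $g_y$ and the definition of $d_y$ then give
\[
(\p_t-\Delta)\big(w_y+d_y\cdot\nabla\bar u_y\big)=-\PP\Div\Big(\bar u_y\otimes_s\Big(\sum_zw_z+w_*\Big)\Big).
\]
Write this in Duhamel form, sum over $y$, and add \eqref{eq:wstar}. The resulting tensor differs from $u^\sigma\otimes u^\sigma$ by the sum of the terms
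\[
\bar u_y\otimes\bar u_y+\bar u_y\otimes_s(d_y\cdot\nabla\bar u_y).
\]
Each of them is annihilated by $\PP\Div$, because $\bar u_y$ is a radial vortex. Hence $u^\sigma$ is a mild solution on $(0,T]$.

\smallskip

{\em Regularity.} We have $\|u^\sigma(t)\|_{L^4_\ul}\le Ct^{-C}$, and this norm is subcritical. The usual smoothing estimates for mild solutions give $\|\nabla^ju^\sigma(t)\|_{L^\infty}\le C_jt^{-C_j}$. Interpolation with the bound for $\|w\|_{H^1_\ul}$ gives the estimate in (i). The equation
\[
\p_tw=\Delta w-\PP\Div\Big(\bar u\otimes_sw+w\otimes w+\sum_{y\ne z}\bar u_y\otimes\bar u_z\Big)
\]
gives such bounds for the time derivatives too. Thus $w$ extends smoothly by zero to $t=0$, and $\bar u$ is smooth there by \eqref{eq:A3}. For $t\ge T$ we use the theorem of \cite{GMS} (see \cite[Theorem 1.1]{Gallay2}). It states that bounded uniformly continuous divergence free data have a unique global mild solution, bounded on bounded time intervals in terms of the supremum norm of the data. This proves (i). Item (iii) holds because every step is a convergent iteration that commutes with translations.

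\smallskip

{\em Distinctness.} Put $A_k:=\|\VV[g^\lin](\tau_k)\|_{H^1_\ul}$. For all large $k$ there is a pure point $y\in Z_k$. Consider the second angular harmonic about $y$ of $\curl\VV[g^\lin](\tau_k)$ in $L^2(B(y,\ell_y))$.
\begin{itemize}
\item By Lemma \ref{lem:linear}, the contribution of $g_y^\lin$ has norm at least $c\,\ell_y^{-3}\Theta_k$. Here we use that, by \eqref{eq:rayleigh}, $\phi_2$ does not vanish identically on any interval.
\item The term $d_y\cdot\nabla\bar u_y$ has only a first harmonic.
\item The other vortices contribute $O(\Theta_k)$, by the Gaussian weight in $X$ and by \eqref{eq:A3}.
\end{itemize}
Hence $A_k\ge c\,\Theta_k$ for large $k$. On the other hand,
\[
\|w-\sigma\VV[g^\lin]\|_{H^1_\ul}\le Ct^{-C}e^{-3\gamma/\sqrt t},
\]
which is $o(\Theta_k)$ at $t=\tau_k$. This proves (ii).
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:stat}}\label{sec:proof}
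Put $d:=M-2$. After permuting the coordinates we may write $\Om=(\Om',\Om'')$, with $\Om':\R^2\to\R^2$ invertible. Let $\Gamma:=\Om'^{-1}\Z^2$, and identify $\T^d$ with $\{0\}\times\T^d\subset\T^M$. For each $\theta$, the points $x$ with $\theta+\Om x\in\T^d$ form a translate of $\Gamma$. A vector $v\in\Gamma$ acts on $\T^d$ as the translation by $\Om''v$.

The scaling of \eqref{eq:ns} replaces $\Om$ by a multiple of itself, and it preserves (DC) and the spaces $H^{l,s}_\Om$. So we may assume that the non-zero vectors of $\Gamma$ have length at least $100$. Let $r_n:=2^{-n}$, and let $B_n\subset\T^d$ be the open ball of radius $r_n$ centered at zero. The next lemma is proved in the Appendix.

\begin{Lem}\label{lem:returns}
There is an integer $N\ge1$ such that the following holds for all large $n$, with $S_n:=n^{-N}r_n^{-d/2}$ and $D_n:=n^Nr_n^{-d/2}$. For each $\vartheta\in\T^d$, the set $\{v\in\Gamma\,|\,\vartheta+\Om''v\in2B_n\}$ is $S_n$-separated. Moreover, there is $v\in\Gamma$ with $|v|\le D_n$ and $\vartheta+\Om''v\in B_{n+1}$.
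\end{Lem}

In particular, the leaves are dense, and the action of $\R^2$ on $\T^M$ is ergodic.

\begin{Prop}\label{prop:qpforest}
For arbitrarily large $k_0$ there is a forest $Z(\theta)$, defined for every $\theta\in\T^M$, with $h_k$ and $\epsilon_k$ independent of $\theta$. It is measurable in $\theta$, satisfies $Z(\theta+\Om x)=Z(\theta)-x$ together with all its data, and has the following properties.
\begin{itemize}
\item[(i)] For almost every $\theta$ it has a pure point.
\item[(ii)] The function $U_0(\theta):=\bar u_\theta(0,0)$ belongs to $H^{l,s}_\Om$ for all $l\ge0$ and $s<d/2$. Each of these norms tends to zero as $k_0\to\infty$.
\item[(iii)] For all $j\ge0$ and $p<\infty$, the function $\theta\mapsto\sup_{t\le\tau_{k_0}}|\nabla^j\bar u_\theta(t,0)|$ belongs to $L^p(\T^M)$.
\end{itemize}
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:qpforest}]
Fix a large $n_0$ and let $n\ge n_0$. The exponents in bounds of the form $n^C$ below do not depend on $n_0$.

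\smallskip

{\em Step 1: Markers.} Let $C_n:=\{x\,|\,\theta+\Om x\in B_n\}$, and put $\vartheta(x):=\theta+\Om x$ for $x\in C_n$. Let $\pi x=x+v$ be the point of $C_{n+1}$ nearest to $x$, with ties broken by a fixed order on the vectors $v\in\Gamma$. By Lemma \ref{lem:returns}, $|v|\le D_n$, and only $Cn^{4N}$ vectors $v$ are possible. The vector $v$ depends only on $\vartheta(x)$. Its level sets divide $B_n$ into {\em pieces} $P$, whose boundaries lie in at most $Cn^{4N}$ spheres of radius at most $r_n$. As for any nearest point map,
\begin{equation}\label{eq:monotone}
(x-\tilde x)\cdot(\pi x-\pi\tilde x)\ge0,\qquad x,\tilde x\in C_n .
\end{equation}

{\em Step 2: Paths.} Put $q_{n_0}=0$, $q_{n+1}=q_n-3D_n$, and $K_n:=n^{4N+1}$. For $x\in C_n$ and each integer $i$ with $K_n\le i\le K_n^2$, define the {\em ideal point}
\[
y^0(x,i):=(1-iK_n^{-2})(\pi x+q_{n+1})+iK_n^{-2}(x+q_n).
\]
Its {\em predecessor} is $y^0(x,i-1)$ if $i>K_n$. If $i=K_n$, its predecessor is $\pi x+q_{n+1}$, which is the ideal point $y^0(\pi x,K_{n+1}^2)$ of stage $n+1$.

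We call a pair $(n,i)$ a {\em generation}. Number the generations by $j=n_0,n_0+1,\dots$, in the order of increasing $n$ and then of decreasing $i$. Thus $n\le j\le n^C$, and predecessors lie in generation $j+1$. Put $H_j:=D_nK_n^{-2}$ if $i>K_n$, and $H_j:=D_nK_n^{-1}$ if $i=K_n$. The distance from an ideal point of generation $j$ to its predecessor lies in $[2H_j,4H_j]$.

By \eqref{eq:monotone}, generation $(n,i)$ is $iK_n^{-2}S_n$-separated. Since $C_{n+1}\subset C_n$, we conclude in both cases that generation $j+1$ is $n^{-2N}K_nH_j$-separated.

\smallskip

{\em Step 3: Removing overlaps.} The offset $y^0(x,i)-x$ depends only on $j$ and on the piece $P$ containing $\vartheta(x)$. When $i=K_n^2$ it does not depend on $P$. We replace these offsets, one at a time in the order of increasing $j$, by vectors $v_{j,P}\in\Gamma$ such that the balls $B_n+\Om''v_{j,P}$ are pairwise disjoint. When $i=K_n^2$ we use one vector and one ball for all $P$.

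This can be done with an error of at most $n^C$. Indeed, by Lemma \ref{lem:returns}, a ball placed earlier at a stage $n'\le n$ forbids an $S_{n'}$-separated set of vectors. At most $n'^C$ balls are placed at stage $n'$. So the number of forbidden vectors in a disc of radius $R$ is at most
\[
\sum_{n_0\le n'\le n}n'^C\big(1+R^2S_{n'}^{-2}\big).
\]
For large $n_0$ and $R=n^{C'}$, this is less than the number of points of $\Gamma$ in the disc.

The points $x+v_{j,P}$ will be called {\em main points}. They are distinct points of one translate of $\Gamma$, so they are at least $100$ apart. The errors $n^C$ are negligible compared with $H_j$ and $S_n/K_n$, which grow exponentially in $n$.

\smallskip

{\em Step 4: Relays.} Let $y$ be a main point of generation $j$, and let $\hat y$ be its predecessor. Then $1.9H_j\le|y-\hat y|\le4.1H_j$. Let $y'$ be the point of the segment $[y,\hat y]$, close to $y$, such that
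\begin{equation}\label{eq:relay}
|y-y'|\,|y'-\hat y|=60H_j .
\end{equation}
Then $14\le|y-y'|\le34$, and $y'-x$ again depends only on $j$ and $P$.

Let $Z_{2j}$ consist of the points $y$, and $Z_{2j+1}$ of the points $y'$. Thus $k_0=2n_0$. Put
\[
y^+=y',\qquad(y')^+=\hat y,\qquad h_{2j}=12,\qquad h_{2j+1}=5H_j,
\]
and
\[
b_y=1,\qquad b_{y'}=\Big(5H_j\big/\,\overline{(y'-\hat y)}\Big)^4 .
\]
Then (F1) holds, $1\le|b_{y'}|\le100$, and $h_k\le e^{k^2}$. Since $y-y'$ and $y'-\hat y$ have the same direction, \eqref{eq:relay} gives (F2). By the separation in Step 2, (F3) holds with
\[
\epsilon_{2j+1}=C(n^{2N}/K_n)^4,\qquad\epsilon_{2j}=C(K_n/S_n)^4 .
\]
There are at most $K_n^2$ generations at stage $n$, and their $\epsilon_k$ add up to at most $Cn^{-2}$. So $\sum\epsilon_k<\infty$.

\smallskip

{\em Step 5: Intensities.} Put $\delta_n:=2^{-\sqrt n}r_n$. For each piece $P$ choose a smooth $\chi_P:\T^d\to[0,1]$ supported in $P$, with $|\nabla^m\chi_P|\le C_m\delta_n^{-m}$. We require that $\chi_P=1$ at the points of $P$ at distance at least $\delta_n$ from its boundary. Give the intensity $\chi_P(\vartheta(x))$ to all points $y,y'$ attached to $x\in C_n$. This completes the construction of the forest.

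To prove (i), start from $x_{n_0}\in C_{n_0}$ and put $x_{n+1}:=\pi x_n$. The points attached to the $x_n$ form a line of ancestors. Those attached to $x_n$ have intensity one unless $\vartheta(x_n)$ lies in a set of measure at most $n^C\delta_nr_n^{d-1}$. Since $x_n-x_{n_0}$ is a vector of $\Gamma$ of length at most $CD_n$, this exception occurs for a set of $\vartheta(x_{n_0})$ of measure at most
\[
CD_n^2\,n^C\delta_nr_n^{d-1}\le n^C2^{-\sqrt n}.
\]
This is summable in $n$. By the Borel--Cantelli lemma, for almost every $\vartheta(x_{n_0})$ the sufficiently high ancestors are pure. Every leaf meets $B_{n_0}$, and the leaves through a null subset of $\T^d$ form a null set. So (i) follows.

The function $U_0$ is a sum over levels $k$ and pieces $P$. In affine coordinates $(\vartheta,x)\in\T^d\times B(0,2)$ on $\T^M$, each summand is $\pm\chi_P(\vartheta)\bar u_k(0,x)$. Since $k\le n^C$, estimate \eqref{eq:A1} and interpolation bound its $H^{l,s}_\Om$ norm by $n^{C(l,s)}r_n^{d/2}\delta_n^{-s}$. There are at most $n^C$ summands at stage $n$. This gives (ii).

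By \eqref{eq:A1} and \eqref{eq:A3}, the function in (iii) is bounded, except when a point of $Z$ lies within distance $2$ of the origin. For points of stage $n$ this happens on a set of measure at most $n^Cr_n^d$, and there the function is at most $n^{C(j)}$. This gives (iii).
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{th:main}]
(i) Apply Theorem \ref{th:forest} to the forests $Z(\theta)$, and put $U^\sigma(t,\theta):=u^\sigma_\theta(t,0)$. By translation invariance, $u_\theta^\sigma(t,x)=U^\sigma(t,\theta+\Om x)$. Theorem \ref{th:forest} (i), Proposition \ref{prop:qpforest} (iii) and dominated convergence give $\nabla^j_\Om U^\sigma\in C([0,\infty),L^p)$.

Convolution along the leaves with an integrable kernel multiplies the $m$-th Fourier coefficient by the symbol of the kernel at $\Lambda_m$. Hence the mild formulation implies
\[
\p_tU^\sigma=\Delta_\Om U^\sigma-\PP_\Om\nabla_\Om\cdot(U^\sigma\otimes U^\sigma),
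\]
where $\PP_\Om$ is the orthogonal projection in $L^2(\T^M)$ onto divergence free fields. All terms are continuous in $L^2$ up to $t=0$. Pairing with $U^\sigma$ gives the energy equality. By Theorem \ref{th:forest} (ii) and Proposition \ref{prop:qpforest} (i), the solutions are pairwise distinct on almost every leaf, and hence as curves in $L^2(\T^M)$. The assertions on $U_0$ follow from Proposition \ref{prop:qpforest} (ii).

(ii) Write $m=(m',m'')\in\Z^2\times\Z^d$. Since $\Om'$ is invertible, $\sum_{m'}\langle\Lambda_m\rangle^{-4}$ is bounded uniformly in $m''$. As $s>d/2$, the Cauchy--Schwarz inequality gives $\sum_m\langle\Lambda_m\rangle|\widehat{(U_0)}_m|<\infty$. So $U_0$ and $\nabla_\Om U_0$ are continuous.

By \cite{GMS}, applied on each leaf, we obtain a solution $V$ such that $V$ and $\nabla_\Om V$ are bounded on bounded time intervals. It is smooth along the leaves for $t>0$. As above, it is a Leray--Hopf solution with energy equality. Let $U$ be any Leray--Hopf solution with the same data. Approximating $V$ by its Fej\'er means, we may use it as a test field for $U$. Together with \eqref{eq:energy} this gives
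\[
\|(U-V)(t)\|_{L^2}^2\le2\int_0^t\|\nabla_\Om V\|_{L^\infty}\|U-V\|_{L^2}^2\,dt' .
\]
Hence $U=V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stat}]
Fix $\Om$ as above. Let $\mathbf P^\sigma$ be the image of the Haar measure of $\T^M$ under $\theta\mapsto u_\theta^\sigma$. These measures are homogeneous and ergodic, and they have the same initial distribution. The moment bounds and the mean energy equality are contained in Theorem \ref{th:main} (i).

The numbers $A_k$ in Theorem \ref{th:forest} are invariant under translations, so by ergodicity they are almost surely constant. Since $\bar u(t)=e^{t\Delta}u_0$, the measure $\mathbf P^\sigma$ is carried by the set
\[
\Big\{u\ \Big|\ \lim_{k\to\infty}A_k^{-1}\big\|u(\tau_k)-e^{\tau_k\Delta}u(0)\big\|_{H^1_\ul}=\sigma\Big\}.
\]
These sets are disjoint, so the measures are mutually singular. The sets are also invariant under the orthogonal group. Averaging each $\mathbf P^\sigma$ over this group gives the isotropic version.
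\end{proof}

\appendix
\section{Appendix}
Here we prove Lemmas \ref{lem:coupling} and \ref{lem:returns}. We first record three bounds, valid for $t\le\tau_{k_0}$ with $\xi=x/\ell_k$:
\begin{align}
|\nabla^j\bar u_k|&\le C_j\kappa_k\ell_k^{-3-j}e^{-|\xi|^2/7},\label{eq:A1}\\
|\nabla^j(\bar u_k-\nabla^\perp\psi_k)|&\le C_j\kappa_ke^{-c/\tau_k}e^{-|\xi|^2/7},\label{eq:A2}\\
|\nabla^j\bar u_k|&\le C_j\kappa_ke^{-c|x|^2/t}e^{-|\xi|^2/7}\qquad\text{for }|x|\ge2 .\label{eq:A3}
\end{align}
Indeed, the derivatives of $(1-\eta)\psi_k(0)$ are bounded by $C_j\kappa_ke^{-c/\tau_k}e^{-|x|^2/(5\ell_k(0)^2)}$. The heat flow of this Gaussian is at most $e^{-|\xi|^2/5}$. This gives \eqref{eq:A1} and \eqref{eq:A2}, even with $5$ in place of $7$. Next, $\eta\psi_k(0)$ is supported in the unit disc and has $L^1$ norm at most $C\kappa_k$. So $|\nabla^j\bar u_k|\le C_j\kappa_ke^{-c|x|^2/t}$ for $|x|\ge2$. A geometric mean of the two bounds, with weights $\frac34$ and $\frac14$, gives \eqref{eq:A3}. Note also that $e^{-2|\xi|^2/7}K^{-1}\le Ce^{-|\xi|^2/28}$.

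\begin{proof}[Proof of Lemma \ref{lem:coupling}]
The first bound in (iii) follows from the Biot--Savart law, since $g_z$ has zero mass and zero first moments. The second follows from \eqref{eq:A1}. For $z=y$, \eqref{eq:A2} shows that $C_{yy}g_y=\Div F_1$ with $\|F_1\|\le C\kappa_y\ell_y^{-1}e^{-c/\ell_y^2}\|g_y\|$. This gives (i) in this case.

Let $z\ne y$, $D:=|y-z|\ge10$, and $\|g_z\|=1$. Split the vorticity of $w_z$ into its parts $\om^{\rm in}$ and $\om^{\rm out}$ inside and outside $B(z,D/4)$. Let $w^{\rm in}$ and $w^{\rm out}$ be their velocities. By the Gaussian weight, the $L^2$ norm of $\om^{\rm out}$ and its moments of order at most two are $O(e^{-cD^2/\ell_z^2})$. Hence the same bound holds for the mass and the first moments of $\om^{\rm in}$.

\smallskip

{\em The outer part.} We have $\|\nabla w^{\rm out}\|_{L^2}=\|\om^{\rm out}\|_{L^2}$. By \eqref{eq:A1} and the Poincar\'e inequality, $w^{\rm out}$ minus its average over $B(y,\ell_y)$ contributes a term $\Div F_1$ with
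\[
\|F_1\|\le C\kappa_y\ell_y^{-1}e^{-cD^2/\ell_z^2}.
\]
So $[\Div F_1]\le C\kappa_yt^{-1/2}e^{-cD^2/\ell_z^2}$.

\smallskip

{\em The inner part.} The field $w^{\rm in}$ is harmonic in $B(y,D/2)$. The multipole expansion gives $|\nabla^jw^{\rm in}|\le C_jD^{-3-j}$ there, and the average of $w^{\rm in}$ over $B(y,\ell_y)$ is $w^{\rm in}(y)$. In the expression
\[
-\Div\big(\bar u_y\,\om^{\rm in}+(w^{\rm in}-w^{\rm in}(y))\curl\bar u_y\big)
\]
split the vector field by a cutoff that equals one on $B(y,2)$ and is supported in $B(y,3)$. By \eqref{eq:A1}, the part near $y$ has norm $\|\cdot\|$ at most $C\kappa_yD^{-4}$ in the variables of $y$. By \eqref{eq:A3}, the rest is $\Div F_1$ with $\|F_1\|\le C\kappa_ye^{-c/t}D^{-4}$. Here we use $|w^{\rm in}(x)-w^{\rm in}(y)|\le CD^{-4}|x-y|$ for $|x-y|\le D/2$, and the factor $e^{-cD^2/t}$ from \eqref{eq:A3} for $|x-y|\ge D/2$. This proves (i).

\smallskip

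In the situation of (ii) we have $\ell_y\asymp\ell_z\asymp\tau_k^{1/2}$, so all the exponentially small terms above are admissible errors. By \eqref{eq:A2} we may also replace $\bar u_k$ by $\nabla^\perp\psi_k$. The levels of $y$ and $z$ have opposite parity. Hence the leading multipole of the stream function of $w^{\rm in}$ is
\[
\frac{(-1)^k}{4\pi}\re\frac{\mathfrak q(g_z)}{\iota_k(x-z)^2}.
\]
The remaining multipoles contribute $O(\ell_zD^{-4})$ to $\nabla w^{\rm in}(y)$. Substitute $\iota_k(x-z)=\iota_k(y-z)+\ell_y\xi$ and expand in $\xi$. The linear term is removed by $c_{yz}$. The quadratic term is
\[
(-1)^k\,\frac3{4\pi}\,\ell_y^2\,\re\frac{\mathfrak q(g_z)\,\xi^2}{\iota_k(y-z)^4},
\]
and the higher terms give a source of size $O(\kappa_k\ell_yD^{-5})$. Finally, a stream function $(-1)^k\ell_y^2\psi(\xi)$ with $\psi$ harmonic produces the source $\kappa_k\chi_y(W'/r)\p_\alpha\psi$. This gives (ii).
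\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:returns}]
By (DC), for $v\in\Gamma\setminus\{0\}$,
\[
\dist(\Om''v,\Z^d)\ge c\,|v|^{-2/d}\big(\log(2+|v|)\big)^{-N_0}.
\]
Consider the lattice $\{(v,\Om''v+m'')\,|\,v\in\Gamma,\ m''\in\Z^d\}$ in $\R^2\times\R^d$. It follows that for some $N_1$ and all small $r$, the convex body
\[
\mathcal K_r:=\big\{(x,\vartheta)\ \big|\ |x|<|\log r|^{-N_1}r^{-d/2},\ |\vartheta|<r\big\}
\]
contains no non-zero lattice point. Taking $r=4r_n$ gives the separation.

The volume of $\mathcal K_r$ is comparable to $|\log r|^{-2N_1}$, and its first successive minimum is at least one. By Minkowski's second theorem, all its successive minima are at most $C|\log r|^{2N_1}$. So every translate of $C|\log r|^{2N_1}\mathcal K_r$ contains a lattice point. Taking $r=n^{-2N_1-1}r_n$ gives the second assertion.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, {\em Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. {\bf 196} (2022).
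\bibitem{Basson} A. Basson, {\em Homogeneous statistical solutions and local energy inequality for 3D Navier--Stokes equations}, Comm. Math. Phys. {\bf 266} (2006).
\bibitem{Bognar} J. Bogn\'ar, {\em Indefinite inner product spaces}, Springer, 1974.
\bibitem{CCDV} G. Cao-Labora, M. Colombo, M. Dolce, P. Ventura, {\em Instability of two-dimensional Taylor--Green vortices}, arXiv:2601.23040.
\bibitem{CDP} A. Cheskidov, M. Dai, S. Palasek, {\em Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations}, arXiv:2511.09556.
\bibitem{CL} A. Cheskidov, X. Luo, {\em $L^2$-critical nonuniqueness for the 2D Navier--Stokes equations}, Ann. PDE {\bf 9} (2023).
\bibitem{Choi} H. Choi, {\em Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.
\bibitem{CP} M. Coiculescu, S. Palasek, {\em Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.
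\bibitem{DFK} S. Dostoglou, A. Fursikov, J. Kahl, {\em Homogeneous and isotropic statistical solutions of the Navier--Stokes equations}, Math. Phys. Electron. J. {\bf 12} (2006).
\bibitem{Gallay1} Th. Gallay, {\em Interaction of vortices in weakly viscous planar flows}, Arch. Ration. Mech. Anal. {\bf 200} (2011).
\bibitem{Gallay2} Th. Gallay, {\em Infinite energy solutions of the two-dimensional Navier--Stokes equations}, arXiv:1411.5156.
\bibitem{GS} Th. Gallay, V. \v Sver\'ak, {\em Arnold's variational principle and its application to the stability of planar vortices}, Anal. PDE {\bf 17} (2024).
\bibitem{GW} Th. Gallay, C. E. Wayne, {\em Invariant manifolds and the long-time asymptotics of the Navier--Stokes and vorticity equations on $\R^2$}, Arch. Ration. Mech. Anal. {\bf 163} (2002).
\bibitem{GM} P. Gent, J. McWilliams, {\em The instability of barotropic circular vortices}, Geophys. Astrophys. Fluid Dyn. {\bf 35} (1986).
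\bibitem{GMS} Y. Giga, S. Matsui, O. Sawada, {\em Global existence of two-dimensional Navier--Stokes flow with nondecaying initial velocity}, J. Math. Fluid Mech. {\bf 3} (2001).
\bibitem{HQSZ1} T. Y. Hou, X. Qin, P. Song, W. Zhang, {\em Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.
\bibitem{HQSZ2} T. Y. Hou, X. Qin, P. Song, W. Zhang, {\em A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}, arXiv:2611.06117.
\bibitem{LZ} Z. Lin, C. Zeng, {\em Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. {\bf 275} (2022).
\bibitem{Lorenz} E. Lorenz, {\em The predictability of a flow which possesses many scales of motion}, Tellus {\bf 21} (1969).
\bibitem{MNY} C. Miao, Y. Nie, W. Ye, {\em Non-uniqueness of smooth solutions to the Navier--Stokes equations on torus $\T^2$}, arXiv:2602.19074.
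\bibitem{ST} X. Sun, P. Topalov, {\em Spatially quasi-periodic solutions of the Euler equation}, arXiv:2209.10022.
\bibitem{Vishik} M. Vishik, {\em Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, I, II}, arXiv:1805.09426, arXiv:1805.09440.
\bibitem{VF} M. I. Vishik, A. V. Fursikov, {\em Mathematical problems of statistical hydromechanics}, Kluwer, 1988.
\bibitem{Zelik} S. Zelik, {\em Infinite energy solutions for damped Navier--Stokes equations in $\R^2$}, J. Math. Fluid Mech. {\bf 15} (2013).
\end{thebibliography}

\end{document}
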